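\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{A double-exponential bound for Ramsey numbers of binary subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $n\ge (2r)^{20r2^k}$, then every $r$-coloring of the nonzero elements of $\F_2^n$ contains a monochromatic subspace of dimension $k$. The classical bound is a tower whose height is linear in $rk$. In particular, every two-coloring contains a monochromatic subspace of size $\Omega(\log n)$, whereas the largest such subspace in a random coloring has size $O(n\log n)$. This reduces to a single exponential the gap in a problem highlighted by Conlon, Fox, Pham and Yepremyan in their work on Ramsey Cayley graphs. The main input is a polynomial-method lemma about difference sets which can be iterated. The same lemma gives a double-exponential bound for Folkman's theorem over every finite field, an exponential bound for off-diagonal Ramsey numbers of binary subspaces and a power-saving bound for sets with no skew corners in any number of dimensions.
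\end{abstract}

\section{Introduction}

Given a coloring of the nonzero elements of $\F_2^n$, we say that a linear subspace is \emph{monochromatic} if all of its nonzero elements have the same color. The \emph{vector space Ramsey number} $R(k;r)$ is the smallest $n$ such that every $r$-coloring of $\F_2^n\setminus\{0\}$ has a monochromatic subspace of dimension $k$. The existence of these numbers follows from the finite unions theorem and is a basic case of the theorem of Graham, Leeb and Rothschild~\cite{GLR}. Since the nonzero elements of a subspace of $\F_2^n$ are the nonempty subset sums of a basis, it is also the analogue in $\F_2^n$ of Folkman's theorem on monochromatic subset sums in the integers.

Our interest in these numbers comes from Alon's conjecture~\cite{Alon} that every group of order $N$ has a Cayley graph whose clique and independence numbers are both $O(\log N)$. Conlon, Fox, Pham and Yepremyan~\cite{CFPY} proved the conjecture for vector spaces of characteristic at least $5$, using two-colorings in which no nontrivial subspace is monochromatic. Over $\F_2^n$ there are no such colorings, and they identified the size of the unavoidable monochromatic subspaces as the thing that must be understood next.

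Let $f(n)$ be the largest integer such that every two-coloring of $\F_2^n\setminus\{0\}$ has a monochromatic subspace of size at least $f(n)$. A random coloring shows that $f(n)=O(n\log n)$ or, equivalently, that $R(k;2)=\Omega(2^k/k)$. It is conjectured in~\cite{CFPY} that $f(n)=O(n)$, and the possibility is raised there that $f(n)$ is much smaller still. The known lower bounds leave a great deal of room for this. Taylor's work on the disjoint unions theorem~\cite{Taylor} bounds $R(k;r)$ by a tower of height linear in $rk$ (see~\cite{BK,FY} for recent work on these numbers). The best lower bound on $f(n)$ reported in~\cite{CFPY}, which comes from adapting Sanders' work on Rado's theorem~\cite{Sanders}, has the form $\log\log\cdots\log n$ with a bounded but unspecified number of logarithms.

We show that one logarithm is enough. The proof is short, gives explicit constants and uses no Fourier analysis, regularity lemma or inverse theorem. We first state our Ramsey results and then describe the density theorem behind them. Throughout, $\log$ denotes the logarithm to base $2$ and $p$ denotes a prime.

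\subsection{Ramsey numbers of subspaces}

Our main result is the following.

\begin{thm}\label{thm:main}
For all positive integers $k$ and $r$,
\[
R(k;r)\le (2r)^{20r2^k}.
\]
In particular, every two-coloring of $\F_2^n\setminus\{0\}$ has a monochromatic subspace of size at least $\frac{1}{160}\log n$.
\end{thm}

Thus, $R(k;2)$ lies between an exponential and a double exponential in $k$. Theorem~\ref{thm:main} is a special case of a result which holds in every positive characteristic and allows different dimensions in different colors. For a tuple $x=(x_1,\dots,x_k)$ of vectors and $I\subseteq[k]$, write $x_I=\sum_{i\in I}x_i$.

\begin{thm}\label{thm:general}
Let $b,k_1,\dots,k_r$ be positive integers and suppose that
\[
n\ge (rp^b)^{20(2^{k_1}+\dots+2^{k_r})}.
\]
Then, for every partition $\F_p^n\setminus\{0\}=S_0\cup S_1\cup\dots\cup S_r$, either $S_0\cup\{0\}$ contains a subspace of dimension $b$ or, for some $c\in[r]$, there are linearly independent vectors $x_1,\dots,x_{k_c}$ with $x_I\in S_c$ for all nonempty $I\subseteq[k_c]$.
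\end{thm}

Taking $b=1$ and $S_0=\emptyset$, we see that Folkman's theorem with $k$ generators and $r$ colors holds in $\F_p^n$ once $n\ge (rp)^{20r2^k}$.

At the other extreme, let $R(a,b)$ be the smallest $n$ such that every red/blue coloring of $\F_2^n\setminus\{0\}$ has a red subspace of dimension $a$ or a blue subspace of dimension $b$. Hunter and Pohoata~\cite{HP} showed that $R(2,b)=O(b^7)$. The case $p=2$ and $r=1$ of Theorem~\ref{thm:general} shows that $R(a,b)$ is at most exponential in $b$ for every fixed $a$. We are not aware of any earlier bound of this type for general $a$.

\begin{cor}\label{cor:off}
For all positive integers $a$ and $b$, $R(a,b)\le 2^{20b2^a}$.
\end{cor}

\subsection{Skew corners}

A \emph{skew corner} is a triple of points $(x,y)$, $(x,y+w)$, $(x+w,y')$ with $w\neq0$. Pratt~\cite{Pratt} raised the problem of estimating the size of sets with no skew corners in connection with fast matrix multiplication. Over the integers, quasipolynomial bounds were proved by Mili\'cevi\'c~\cite{Mil} and by Jaber, Lovett and Ostuni~\cite{JLO}. Over $\F_q^n$, Pohoata and Zakharov~\cite{PZ} obtained a power saving.

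We will need a version of this pattern in $k$ dimensions. Let $G$ be an abelian group and $A\subseteq G^k$. We say that $w\in G$ is a \emph{skew difference of $A$ at} $x\in A$ if, for every $i\in[k]$, there is a point of $A$ whose first $i$ coordinates are
\[
x_1,\ \dots,\ x_{i-1},\ x_i+w.
\]
We write $\Omega(A)$ for the set of all $w$ which are a skew difference of $A$ at some point of $A$, and we call $A$ \emph{skew-corner-free} if $\Omega(A)\subseteq\{0\}$. For $k=1$, $\Omega(A)$ is the difference set $A-A$. For $k=2$, we recover the notion above. We extend the power saving of Pohoata and Zakharov to all $k$.

\begin{thm}\label{thm:skew}
Every skew-corner-free subset of $(\F_p^n)^k$ has size at most $p^{(k-\gamma)n}$, where $\gamma=p^{-16\cdot2^k}$.
\end{thm}

The relevance of this pattern is that a skew difference of a family of tuples can be added to all of the subset sums of one of those tuples at once. This yields the following counting result, which has polynomial dependence on the density for every $k$. As we explain in the concluding remarks, the corresponding statement for cyclic groups is false already for $k=2$.

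\begin{thm}\label{thm:blowup}
Let $G=\F_p^n$, $0<\delta\le1$ and $C=p^{20\cdot 2^k}$, and let $S_I\subseteq G$ for each nonempty $I\subseteq[k]$. Suppose that at least $\delta|G|^k$ tuples $x\in G^k$ satisfy $x_I\in S_I$ for all such $I$. Then at least $(\delta/p)^C|G|^{k+1}$ pairs $(x,w)\in G^k\times G$ satisfy both $x_I\in S_I$ and $x_I+w\in S_I$ for all such $I$.
\end{thm}

To prove Theorem~\ref{thm:main}, we keep a dense family of monochromatic tuples in each color and look for a nonzero $w$ which is a skew difference of all of these families. Whatever the color of $w$, it extends a tuple of that color. The difficulty is that the sets of skew differences may be sparse, so we need a reason for them to intersect.

The reason we find is that, if $A$ is dense, then $\Omega(A)$ contains the support of a low-degree polynomial which does not vanish at the origin. Any collection of such sets whose degrees have a small enough sum has a common nonzero element, by the Chevalley--Warning argument. For $k=1$, the existence of the polynomial is essentially a dual form of Green's proof of S\'ark\"ozy's theorem in function fields~\cite{Green}, which rests on the rank bound of Croot, Lev and Pach~\cite{CLP} (see also~\cite{EG}). Our key observation is that the argument survives if, at each point $x$ of a dense set, we only count those differences lying in the support of a low-degree polynomial $F_x$, even when $F_x$ depends on $x$ in an arbitrary way. The output of the argument then has the same form as its input, so it can be applied once for each coordinate.

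\paragraph{Organization of the paper.} In Section~\ref{sec:poly}, we prove the key lemma on difference sets. We iterate it in Section~\ref{sec:skew} to prove a strengthening of Theorem~\ref{thm:skew}. In Section~\ref{sec:ramsey}, we turn this into a counting result and deduce Theorems~\ref{thm:main}, \ref{thm:general} and~\ref{thm:blowup}. We close by discussing the problems that remain open.

\section{Polynomials supported on difference sets}\label{sec:poly}

In this section and the next, $V=\F_p^D$ for a positive integer $D$. The \emph{density} of a subset $A$ of a finite set $X$ is $|A|/|X|$.

\subsection{Preliminaries}

Every function $F:V\to\F_p$ is given by a unique polynomial in which each variable has degree at most $p-1$, and we write $\deg F$ for the total degree of this polynomial. The degree is subadditive under products and does not increase under affine substitutions. For real $d\geq 0$, let $\mathcal P_d$ be the space of functions of degree at most $d$ and let $m(d)$ be its dimension.

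The sum $\sum_{t\in\F_p}t^a$ is $0$ for $0\le a<p-1$ and $-1$ for $a=p-1$. Hence,
\begin{equation}\label{eq:sum}
\sum_{v\in V}F(v)=0\quad\text{whenever }\deg F<(p-1)D.
\end{equation}
For $0<\theta\le1/2$, every exponent vector $a\in\mathbb Z_{\ge0}^D$ with $a_1+\dots+a_D\le\theta D$ has $\theta^{a_1+\dots+a_D-\theta D}\ge1$. Summing over all $a\in\mathbb Z_{\ge0}^D$ gives
\begin{equation}\label{eq:dim}
m(\theta D)\le\theta^{-\theta D}(1-\theta)^{-D}\le(e^2/\theta)^{\theta D}.
\end{equation}

We will use the following form of the Croot--Lev--Pach lemma, whose proof we include for completeness.

\begin{lem}\label{lem:clp}
Let $d\ge0$ and let $\lambda:V\to\F_p$ satisfy $\sum_{v\in V}\lambda(v)F(v)=0$ for all $F\in\mathcal P_d$. Then the matrix $(\lambda(y-x))_{x,y\in V}$ has rank at most $2|V|\exp(-d^2/(2p^2D))$ over $\F_p$.
\end{lem}

\begin{proof}
We may assume that $\lambda\neq0$. Let $\prod_i v_i^{a_i}$ be a monomial of $\lambda$ of maximum degree and let $F(v)=\prod_iv_i^{p-1-a_i}$. Every other monomial of $\lambda$ has exponent less than $a_i$ in $v_i$ for some $i$, so its product with $F$ sums to zero over $V$. It follows that $\sum_v\lambda(v)F(v)\neq0$. Hence, $\deg F>d$, which means that $\deg\lambda<(p-1)D-d$.

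Let $h=((p-1)D-d)/2$. Each monomial in the expansion of $\lambda(y-x)$ has degree at most $h$ in $x$ or degree at most $h$ in $y$. Grouping the terms according to such a factor, we can write the matrix as a sum of $2m(h)$ matrices of rank at most one. Finally, $m(h)/|V|$ is the probability that a sum of $D$ independent uniform elements of $\{0,\dots,p-1\}$ is at least $d/2$ below its mean. By Hoeffding's inequality, this is at most $\exp(-d^2/(2(p-1)^2D))$.
\end{proof}

\subsection{Thick sets}

We say that $\Omega\subseteq V$ is \emph{$d$-thick} if there is $F\in\mathcal P_d$ such that $F(0)\neq0$ and $F$ vanishes outside $\Omega$. We call such an $F$ a \emph{witness}. The property is stronger for smaller $d$, is inherited by supersets and implies that $0\in\Omega$. The whole space $V$ is $0$-thick.

\begin{lem}\label{lem:thick}
Suppose that $\Omega_c\subseteq V$ is $d_c$-thick for each $c\in[r]$ and let $d=d_1+\dots+d_r$. If $b$ is a positive integer with $p^{b-1}d+b-1<D$, then $\Omega_1\cap\dots\cap\Omega_r$ contains a subspace of dimension $b$.
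\end{lem}

\begin{proof}
Let $F$ be the product of witnesses for the $\Omega_c$, so $F\in\mathcal P_d$ and $F(0)\neq0$. It suffices to find a subspace of dimension $b$ on which $F$ has no zeros. Suppose that we have found such a subspace $W$ of dimension $i<b$, starting from $W=\{0\}$. Choose linear forms $\ell_1,\dots,\ell_i$ whose common kernel is a complement of $W$ and set
\[
P(u)=\prod_{j=1}^i\left(1-\ell_j(u)^{p-1}\right)\prod_{v\in W}\ \prod_{t\in\F_p\setminus\{0\}}F(tu+v).
\]
Then $P(0)\neq0$ and $\deg P\le(p-1)(i+p^id)<(p-1)D$. By~\eqref{eq:sum}, there is $u\neq0$ with $P(u)\neq0$. All of the $\ell_j$ vanish at $u$, so $u\notin W$, and $F$ has no zeros on the span of $W$ and $u$. This completes the induction.
\end{proof}

Our key lemma is the following.

\begin{lem}\label{lem:key}
Let $d,d'\ge0$ and let $T\subseteq V$ satisfy
\[
\frac{|T|}{|V|}>2\,m(d')\exp\left(-\frac{d^2}{2p^2D}\right).
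\]
If $\Omega_x\subseteq V$ is $d'$-thick for each $x\in T$, then
\[
\Omega=\bigcup_{x\in T}\big(\Omega_x\cap(T-x)\big)
\]
is $d$-thick.
\end{lem}

\begin{proof}
Since $T$ is nonempty, $0\in\Omega$. Suppose that $\Omega$ is not $d$-thick, so every $F\in\mathcal P_d$ which vanishes outside $\Omega$ also vanishes at $0$. Then, as a linear functional on $\mathcal P_d$, evaluation at $0$ is a linear combination of the evaluations at the points of $V\setminus\Omega$. That is, there is $\lambda:V\to\F_p$ such that $\lambda(0)=1$, $\lambda$ vanishes on $\Omega\setminus\{0\}$ and $\sum_v\lambda(v)F(v)=0$ for all $F\in\mathcal P_d$.

For each $x\in T$, let $F_x\in\mathcal P_{d'}$ be a witness for $\Omega_x$. Consider the matrix $M$ with rows and columns indexed by $T$ and entries
\[
M(x,y)=\lambda(y-x)\,F_x(y-x).
\]
The diagonal entries $F_x(0)$ are nonzero. If $y\neq x$ and $F_x(y-x)\neq0$, then $y-x$ is a nonzero element of $\Omega_x\cap(T-x)$, so $\lambda(y-x)=0$. Therefore, $M$ is a diagonal matrix of rank $|T|$.

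On the other hand, each row of the matrix $(F_x(y-x))_{x,y\in T}$ is the restriction to $T$ of a function in $\mathcal P_{d'}$. This matrix therefore has rank at most $m(d')$, however $F_x$ depends on $x$. The rank of an entrywise product is at most the product of the ranks, so Lemma~\ref{lem:clp} gives
\[
|T|\le 2|V|\exp\left(-\frac{d^2}{2p^2D}\right)m(d'),
\]
contradicting our assumption.
\end{proof}

\section{Skew corners}\label{sec:skew}

We now show that the set of skew differences of a dense set is thick. It is convenient to allow $k=0$. In that case, $V^0$ consists of the empty tuple and $\Omega(V^0)=V$.

\begin{thm}\label{thm:thick}
Let $k\ge0$ be an integer, $L\ge0$ and $0<\theta\le1/p$. If $A\subseteq V^k$ has density at least $p^{-L}$ and
\[
D\ge(L+2k)\,\theta^{-16\cdot2^k},
\]
then $\Omega(A)$ is $\theta D$-thick.
\end{thm}

\begin{proof}
Write $\theta=p^{-s}$, so $s\ge1$, and let $g(s)=s+2\log_ps+15$. Since $g(1)=16$ and $g'(s)<4$ for $s\ge1$, we have $g(s)\le16s$. It therefore suffices to prove the conclusion under the weaker assumption
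\begin{equation}\label{eq:ind}
D\ge(L+2k)\,p^{2^kg(s)}.
\end{equation}
We do this by induction on $k$, for all $L\ge0$ and $s\ge1$ simultaneously. When $k=0$, the set $A$ is nonempty and $\Omega(A)=V$ is $0$-thick.

Suppose that $k\ge1$. For $x\in V$, let $A_x=\{y\in V^{k-1}:(x,y)\in A\}$. Let $T$ be the set of $x$ for which $A_x$ has density at least $p^{-L-1}$. By averaging, $T$ has density at least $p^{-L}-p^{-L-1}\ge p^{-L-1}$. If $x$ and $x+w$ are both in $T$ and $w$ is a skew difference of $A_x$ at $y$, then $w$ is a skew difference of $A$ at $(x,y)$. Hence,
\begin{equation}\label{eq:rec}
\Omega(A)\supseteq\bigcup_{x\in T}\big(\Omega(A_x)\cap(T-x)\big).
\end{equation}

Set $s'=2s+\log_ps+8$ and $\theta'=p^{-s'}=\theta^2/(p^8s)$. As $s'\le11s$ and $2\log_p11<7$, we have
\[
g(s')\le(2s+\log_ps+8)+(2\log_ps+7)+15\le2g(s).
\]
Thus, \eqref{eq:ind} remains true with $(k,L,s)$ replaced by $(k-1,L+1,s')$. By induction, $\Omega(A_x)$ is $\theta'D$-thick for every $x\in T$.

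It remains to check the hypothesis of Lemma~\ref{lem:key} with $d=\theta D$ and $d'=\theta'D$. Since $2+s'\ln p\le s(2+11\ln p)\le8sp$ and $p^5\ge32$, the bound~\eqref{eq:dim} gives
\[
\ln m(\theta'D)\le\theta'D(2+s'\ln p)\le\frac{8\theta^2D}{p^7}\le\frac{\theta^2D}{4p^2}.
\]
Moreover, \eqref{eq:ind} implies that $\theta^2D\ge(L+2)p^{30}>4p^2(L+2)\ln p$. Therefore,
\[
2\,m(\theta'D)\exp\left(-\frac{\theta^2D}{2p^2}\right)\le2\exp\left(-\frac{\theta^2D}{4p^2}\right)<2p^{-L-2}\le\frac{|T|}{|V|}.
\]
By Lemma~\ref{lem:key} and~\eqref{eq:rec}, $\Omega(A)$ is $\theta D$-thick.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:skew}]
Let $A\subseteq(\F_p^n)^k$ be a nonempty skew-corner-free set of density $p^{-L}$. If $\gamma n\ge L+2k$, then Theorem~\ref{thm:thick} with $D=n$ and $\theta=1/p$ shows that $\Omega(A)$ is $(n/p)$-thick. By Lemma~\ref{lem:thick} with $r=b=1$, it then contains a nonzero element, a contradiction. Hence, $L>\gamma n-2k$.

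For each positive integer $t$, we may view $A^t$ as a subset of $(\F_p^{tn})^k$. Each of the $t$ components of a skew difference of $A^t$ is a skew difference of $A$, so $A^t$ is also skew-corner-free. Thus, $tL>\gamma tn-2k$. Letting $t\to\infty$ gives $L\ge\gamma n$, as required.
\end{proof}

\section{Monochromatic subspaces}\label{sec:ramsey}

Throughout this section, $G=\F_p^n$. We first record the connection between skew differences and subset sums.

\begin{lem}\label{lem:extend}
Let $S_I\subseteq G$ for each nonempty $I\subseteq[k]$ and let $A$ be the set of $x\in G^k$ with $x_I\in S_I$ for all such $I$. If $w$ is a skew difference of $A$ at $x$, then $x_I+w\in S_I$ for all nonempty $I\subseteq[k]$.
\end{lem}

\begin{proof}
Let $i$ be the largest element of $I$. There is $y\in A$ whose first $i$ coordinates are $x_1,\dots,x_{i-1},x_i+w$, and then $x_I+w=y_I\in S_I$.
\end{proof}

\subsection{Counting common skew differences}

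Theorem~\ref{thm:thick} and Lemma~\ref{lem:thick} produce a common skew difference of several dense sets. In order to iterate, we need many pairs consisting of a point and a skew difference at that point. We obtain these by working in a random subspace of small dimension. This averaging idea goes back to Varnavides~\cite{Var}, and it was combined with the polynomial method by Fox and Lov\'asz~\cite{FL}.

\begin{lem}\label{lem:count}
Let $b$ and $r$ be positive integers, let $Q=rp^b$ and let $S_1,\dots,S_r$ be subsets of $G\setminus\{0\}$ whose union meets every subspace of dimension $b$. For each $c\in[r]$, let $A_c\subseteq G^{j_c}$ have density at least $p^{-L_c}$, where $j_c,L_c\ge0$. Suppose that $D\le n$ is an integer with
\begin{equation}\label{eq:D}
D\ge(L_c+1+2j_c)\,Q^{16\cdot2^{j_c}}\quad\text{for all }c\in[r].
\end{equation}
Then, for some $c\in[r]$, the set
\[
A_c^+=\{(x,w)\in A_c\times S_c: w\text{ is a skew difference of }A_c\text{ at }x\}
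\]
has density at least $p^{-(j_c+3)D}$ in $G^{j_c+1}$.
\end{lem}

\begin{proof}
By~\eqref{eq:D}, we have $D\ge Q^{16}\ge\max(2b,2r)$ and $\sum_c(L_c+1)\le rD/Q^{16}\le D$.

Let $V=\F_p^D$. Choose an injective linear map $\varphi:V\to G$ and points $z^c\in G^{j_c}$ for $c\in[r]$, all uniformly and independently at random. Applying $\varphi$ to tuples coordinate by coordinate, set
\[
B_c=\{y\in V^{j_c}:z^c+\varphi(y)\in A_c\}.
\]
Conditional on $\varphi$, the densities of the $B_c$ are independent random variables in $[0,1]$, and the density of $B_c$ has mean at least $p^{-L_c}$. It is therefore at least $p^{-L_c-1}$ with probability at least $p^{-L_c}-p^{-L_c-1}\ge p^{-L_c-1}$. Let $\mathcal E$ be the event that this happens for every $c$, so that $\mathbb P(\mathcal E)\ge p^{-D}$.

Suppose that $\mathcal E$ holds. By Theorem~\ref{thm:thick} with $\theta=1/Q$, each $\Omega(B_c)$ is $(D/Q)$-thick. Since
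\[
p^{b-1}\cdot\frac{rD}{Q}+b-1=\frac Dp+b-1<D,
\]
Lemma~\ref{lem:thick} gives a subspace $W$ of dimension $b$ which is contained in every $\Omega(B_c)$. The subspace $\varphi(W)$ also has dimension $b$, so there are $c\in[r]$ and a nonzero $u\in W$ with $\varphi(u)\in S_c$. Choose $y\in B_c$ such that $u$ is a skew difference of $B_c$ at $y$. Then $\varphi(u)$ is a skew difference of $A_c$ at $z^c+\varphi(y)$, so
\begin{equation}\label{eq:hit}
(z^c+\varphi(y),\varphi(u))\in A_c^+.
\end{equation}

Let $\delta_c$ be the density of $A_c^+$. For fixed $c$, $y$ and $u\neq0$, the pair in~\eqref{eq:hit} is uniformly distributed on $G^{j_c}\times(G\setminus\{0\})$, so~\eqref{eq:hit} holds with probability at most $2\delta_c$. A union bound over $c$, $y$ and $u$ now gives
\[
p^{-D}\le\mathbb P(\mathcal E)\le\sum_{c=1}^r2\delta_c\,p^{(j_c+1)D}.
\]
As $2r\le p^D$, some $c$ satisfies $\delta_c\ge p^{-(j_c+3)D}$.
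\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Let $A$ be as in Lemma~\ref{lem:extend}, write $\delta=p^{-L}$ and set $D=\lceil L+1+2k\rceil p^{16\cdot2^k}$. If $D\le n$, we apply Lemma~\ref{lem:count} with $r=b=1$, $A_1=A$ and $S_1=G\setminus\{0\}$. By Lemma~\ref{lem:extend}, the pairs $(x,w)$ that we wish to count then have density at least $p^{-(k+3)D}$. If $D>n$, the pairs with $w=0$ already have density at least $p^{-L-n}\ge p^{-2D}$. In either case, the result follows from
\[
(k+3)D\le(k+3)(2k+2)(L+1)p^{16\cdot2^k}\le C(L+1).\qedhere
\]
\end{proof}

\subsection{Proofs of the Ramsey bounds}

For $S\subseteq G$ and $j\ge0$, let $\mathcal A_j(S)$ be the set of $x\in G^j$ with $x_I\in S$ for all nonempty $I\subseteq[j]$. In particular, $\mathcal A_0(S)=G^0$. By Lemma~\ref{lem:extend}, if $w\in S$ is a skew difference of $\mathcal A_j(S)$ at $x$, then $(x,w)\in\mathcal A_{j+1}(S)$.

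\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $Q=rp^b$ and $t=2^{k_1}+\dots+2^{k_r}$, so that $n\ge Q^{20t}$. We may assume that $S_0\cup\{0\}$ contains no subspace of dimension $b$, so every such subspace meets $S_1\cup\dots\cup S_r$.

We run a process which maintains nonnegative integers $j_c$ and $L_c$ for $c\in[r]$ with the following two properties:
\begin{itemize}
\item The set $\mathcal A_{j_c}(S_c)$ has density at least $p^{-L_c}$ for every $c\in[r]$.
\item The inequalities~\eqref{eq:D} hold for
\[
D=Q^{16}\prod_{c=1}^r\prod_{j=1}^{j_c}Q^{18\cdot2^j}.
\]
\end{itemize}
Both properties hold at the start, when we set $j_c=L_c=0$ for all $c$. We stop as soon as $j_c=k_c$ for some $c$.

Suppose that the process has not yet stopped. Then $\sum_{j=1}^{j_c}2^j\le2^{k_c}-2$ for each $c$, so $D\le Q^{18t}\le n$. We may therefore apply Lemma~\ref{lem:count} with $A_c=\mathcal A_{j_c}(S_c)$. Since $A_c^+\subseteq\mathcal A_{j_c+1}(S_c)$, we obtain a color $c$ such that, with $j=j_c+1$, the set $\mathcal A_j(S_c)$ has density at least $p^{-(j+2)D}$. We replace $j_c$ by $j$ and $L_c$ by $(j+2)D$, leaving the other colors unchanged. The first property is preserved. For the second, note that
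\begin{equation}\label{eq:step}
(j+2)D+1+2j\le(3j+3)D\le Q^{2\cdot2^j}D.
\end{equation}
The step multiplies $D$ by $Q^{18\cdot2^j}$, so~\eqref{eq:D} holds for the color $c$ after the step. It continues to hold for the other colors because $D$ has increased.

Each step increases some $j_c$, so the process stops with $j_c=k_c$ for some $c$. Write $k=k_c$ and let $D\le Q^{18t}$ be the value used in the last step. By~\eqref{eq:step}, $(k+2)D+k\le Q^{20t}\le n$. Hence, $\mathcal A_k(S_c)$ has density at least $p^{-(k+2)D}\ge p^{k-n}$. The linearly dependent $k$-tuples have density at most $\sum_{i=0}^{k-1}p^{i-n}<p^{k-n}$, so $\mathcal A_k(S_c)$ contains a linearly independent tuple, as required.
\end{proof}

\begin{proof}[Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:off}]
Over $\F_2$, the nonempty subset sums of $k$ linearly independent vectors are exactly the nonzero elements of a subspace of dimension $k$. The bound on $R(k;r)$ is therefore the case of Theorem~\ref{thm:general} with $p=2$, $b=1$, $S_0=\emptyset$ and $k_1=\dots=k_r=k$. Corollary~\ref{cor:off} is the case with $p=2$, $r=1$ and $k_1=a$.

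In particular, $R(k;2)\le2^{80\cdot2^k}$. If $\log n\ge160$, then the largest $k$ with $80\cdot2^k\le\log n$ is positive and satisfies $2^k>\frac1{160}\log n$, which gives the last assertion of Theorem~\ref{thm:main}. For smaller $n$, any one-dimensional subspace suffices.
\end{proof}

\section{Concluding remarks}

\noindent{\bf The remaining gap.} We now know that $f(n)=\Omega(\log n)$ and $f(n)=O(n\log n)$. We have not improved the upper bound, so both the conjecture of Conlon, Fox, Pham and Yepremyan that $f(n)=O(n)$ and Alon's conjecture for $\F_2^n$ remain open.

The second exponential in Theorem~\ref{thm:main} has a single source, namely, that the relative degree $\theta$ is roughly squared at each step of the induction in Theorem~\ref{thm:thick}. If the exponent $16\cdot2^k$ in that theorem could be replaced by a polynomial in $k$, then the argument of Section~\ref{sec:ramsey} would give $R(k;2)\le2^{k^{O(1)}}$. A natural first question is whether Theorem~\ref{thm:skew} holds with $\gamma=p^{-k^{O(1)}}$.

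\vspace{3mm}

\noindent{\bf Subspaces in odd characteristic.} For odd $p$, Theorem~\ref{thm:general} gives monochromatic subset sums, but not monochromatic subspaces in a coloring of the lines through the origin. To obtain these by our method, one would need a version of Theorem~\ref{thm:thick} in which the pair $x_i,x_i+w$ is replaced by the whole affine line through these points. We do not know how to prove this even for $p=3$, which is the other characteristic left open in~\cite{CFPY}.

\vspace{3mm}

\noindent{\bf Cyclic groups.} Behrend's sphere construction~\cite{Beh} shows that Theorem~\ref{thm:blowup} has no analogue in $\mathbb Z_N$. Indeed, if $x,y,w\in\mathbb Z^d$ and adding $w$ preserves the lengths of $x$, $y$ and $x+y$, then
\[
2\langle x,w\rangle=2\langle y,w\rangle=2\langle x+y,w\rangle=-|w|^2,
\]
which forces $w=0$. By the pigeonhole principle, there are three spheres about the origin which contain $x$, $y$ and $x+y$, respectively, for at least a $(4dM^2)^{-3}$ fraction of the pairs $x,y\in[M]^d$. Take $M=2^d$ and $N=(10M)^d$, and map the points of $[2M]^d$ on these spheres to $\mathbb Z_N$ by reading them as integers in base $10M$. This gives an example with $k=2$ and $\delta=\exp(-O(\sqrt{\log N}))$ in which only $w=0$ occurs. Thus, a comparable bound for Folkman's theorem in the integers would require a different argument.

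\end{document}
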